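# $C^1$-generic symplectomorphisms with positive entropy are Bernoulli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $C^1$-generic symplectomorphism of a closed connected manifold either has all Lyapunov exponents zero almost everywhere, or is partially hyperbolic and measurably isomorphic to a Bernoulli shift. The Bernoulli property holds even though the center exponents vanish. We also prove that $C^1$-generic volume-preserving Anosov diffeomorphisms are Bernoulli.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $d$, with normalized volume $m$. We count Anosov diffeomorphisms as partially hyperbolic.

**Previous results.** Bochi [B] proved that for generic $f\in\mathrm{Diff}^1_\omega(M)$ the Oseledets splitting along almost every orbit is trivial or dominated, hence partially hyperbolic. He also proved that a generic partially hyperbolic symplectomorphism has zero center exponents. Avila, Bochi and Wilkinson [ABW] proved that such a map is ergodic. The strongest form of the dichotomy known to us is due to Avila, Crovisier and Wilkinson [ACW2]:

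> For generic $f\in\mathrm{Diff}^1_\omega(M)$, either all Lyapunov exponents vanish almost everywhere, or $f$ is partially hyperbolic and ergodic.

In the volume-preserving category, the same authors proved that generic diffeomorphisms with positive entropy are weakly mixing. They asked whether these maps are Bernoulli, or at least mixing, and noted that genericity of mixing was open even among Anosov diffeomorphisms [ACW1, Question 3].

**New results.**

**Theorem A.** *Every $f$ in a residual subset of $\mathrm{Diff}^1_\omega(M)$ satisfies exactly one of the following.*

1. *All Lyapunov exponents of $f$ vanish almost everywhere.*
2. *There is a partially hyperbolic splitting $TM=E^u\oplus E^c\oplus E^s$ whose center exponents vanish almost everywhere, and $(f,m)$ is isomorphic to a Bernoulli shift.*

The new assertion is the Bernoulli property. It follows that a generic symplectomorphism with positive entropy is a K-system, is mixing of all orders, and is determined up to measurable isomorphism by its entropy. We make no claim about ergodicity in case 1.

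The proof also settles the Anosov case of the question above.

**Theorem B.** *A $C^1$-generic volume-preserving Anosov diffeomorphism of a closed connected manifold is Bernoulli.*

**Method.** There are two difficulties. With zero exponents, even smooth K-systems need not be Bernoulli [K]. Moreover, generic $C^1$ maps have no bounded distortion.

We add independent random perturbations at infinitely many scales to a smooth map from [ABW]. A second moment estimate shows that, for almost every resulting map, most unstable disks approximately equidistribute at exponentially small scales (§§4–6). This is fast enough to overcome the growth in the center. A relative entropy argument then gives approximate independence of long orbit blocks on a whole $C^1$-neighborhood (§7).

Several ideas come from earlier work.

- Equidistribution at exponentially small scales was used to prove the Bernoulli property by Dolgopyat, Kanigowski and Rodriguez Hertz [DKR], assuming exponential mixing.
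- Random perturbations of partially hyperbolic maps appear in [T] and [LZ].
- The criterion in §2 is a variant of Shields' almost block independence [S].
- Baire arguments for the Bernoulli property appear in [GTW].
- The entropy computation in §7 is in the spirit of Ledrappier [L].

## 2. A criterion for the Bernoulli property

Riemannian metrics are normalized so that $\operatorname{diam}M\le1$. Put
$$d^f_L(x,y)=\frac1L\sum_{i=0}^{L-1}\operatorname{dist}(f^ix,f^iy).$$
Let $\mathcal W^f_L(\nu,\nu')$ be the infimum of $\int d_L^f$ over couplings of the probability measures $\nu,\nu'$. It is at most $\mathrm{TV}(\nu,\nu')=\sup_E|\nu(E)-\nu'(E)|$.

Call a volume-preserving $f$ **$\gamma$-block independent** if there are $L\geq1$ and random points $z,Y_0,Y_1,\dots$, each of law $m$, such that the $Y_j$ are mutually independent and
$$\limsup_{J\to\infty}\frac1J\sum_{j<J}\mathbb E\,d^f_L(f^{jL}z,Y_j)\le\gamma .$$

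**Lemma 1.** *If $f$ is $\gamma$-block independent for every $\gamma>0$, then $(f,m)$ is Bernoulli.*

*Proof.* Let $\mathcal P$ be a finite partition with null boundary. Put $X_i=\mathcal P(f^iz)$, and $X'_{jL+i}=\mathcal P(f^iY_j)$ for $0\le i<L$. Let $X,X'$ be the words indexed by $[0,JL)$, and let $X^-=(X_i)_{i<0}$. By Markov's inequality, the expected normalized Hamming distance between $X$ and $X'$ is at most $\gamma'+o(1)$ as $J\to\infty$, where
$$\gamma'=\sqrt\gamma+m\{x:\operatorname{dist}(x,\partial\mathcal P)\le\sqrt\gamma\}.$$

Keeping the joint law of $(X,X')$, make $X'$ conditionally independent of $X^-$ given $X$. The mutual information then satisfies
$$I(X';X^-)\le I(X;X^-)=H(X)-JL\,h_m(f,\mathcal P)=o(J).$$
The word $X'$ consists of $J$ independent blocks. Marton's inequality [M] states that $\bar d(\nu,\pi)\le (D(\nu\|\pi)/2J)^{1/2}$ for a $J$-fold product measure $\pi$. Here $\bar d$ is the transport distance for the normalized Hamming metric, and $D$ is relative entropy. Hence $\mathbb E\,\bar d(\mathrm{law}(X'|X^-),\mathrm{law}(X'))\to0$, and so
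$$\limsup_{J\to\infty}\mathbb E\,\bar d\big(\mathrm{law}(X|X^-),\mathrm{law}(X)\big)\le2\gamma'.$$

Since $\gamma'\to0$ as $\gamma\to0$, the partition $\mathcal P$ is very weak Bernoulli. By Ornstein's theorems [O], such a partition generates a Bernoulli factor, and a system generated by an increasing sequence of Bernoulli factors is Bernoulli. Apply this to refining partitions with diameters tending to zero. ∎

## 3. Setting

### 3.1. Constants, cones and charts

We use the partially hyperbolic splitting of minimal center dimension and write $E^{cs}=E^c\oplus E^s$. Fix a partially hyperbolic symplectomorphism $f_*$ such that this dimension is constant near $f_*$ and the center exponents of $f_*$ vanish almost everywhere. Such maps are dense among partially hyperbolic symplectomorphisms by [B]; see also [ABW, §3.1].

Take an adapted metric [G] and $\chi>0$ such that $Df_*$ expands $E^u$ by more than $e^\chi$. Fix $0<\varepsilon<1/100$ and set
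$$\beta=\frac1{2d+2},\qquad R=\frac{12d+3}{\beta},\qquad c=\frac{\chi}{8(6d+1)},\qquad r_n=e^{-cn}.$$

The letter $Q$ denotes positive constants **depending only on $d$**. Only finitely many occur. Fix $0<\lambda<\chi/100$ with $Q\lambda<c\varepsilon$ for all of them. Constants $C$ may depend on all the data fixed in this section, but not on times, frequencies or random parameters.

The functions $\frac1N\log^+\|Df_*^N|E^{cs}\|$ are continuous, uniformly bounded, and tend to zero almost everywhere. So there are $N$ and a smooth $\varphi\ge0$ with
$$\|Df_*^N|E^{cs}(x)\|<e^{N\varphi(x)}\quad\text{for all }x,\qquad \int\varphi\,dm<\varepsilon\lambda .$$
Write $\varphi_n$ for the $n$-th Birkhoff sum of $\varphi$ under the map being considered.

Choose narrow cone fields $\mathcal C^u,\mathcal C^{cs}$ around $E^u,E^{cs}$. On every sufficiently small neighborhood $\mathcal U$ of $f_*$, the cones contain the corresponding bundles and the following hold for all $f\in\mathcal U$.

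- **(C1)** $Df$ preserves $\mathcal C^u$ and expands its vectors by at least $e^\chi$, and $Df^{-1}$ preserves $\mathcal C^{cs}$.
- **(C2)** If $w\in T_xM$ and $Df^nw\in\mathcal C^{cs}$, then $\|Df^nw\|\le Ce^{\varphi_n(x)}\|w\|$.

To obtain (C2), arrange that $\|Df^Nw\|\le e^{N\varphi(x)}\|w\|$ on $\mathcal C^{cs}$. Apply this along each residue class of times modulo $N$, and average the $N$ resulting logarithmic inequalities.

For $f\in\mathcal U$, the maximal ergodic inequality gives
$$m(G_f)>1-\varepsilon,\qquad\text{where}\quad G_f=\{x:\varphi_n(x)\le\lambda n\ \text{ for all }n\ge1\}.\tag{1}$$

Fix finitely many charts with coordinates $x=(u,v)\in(-1,1)^{\dim E^u}\times(-1,1)^{\dim E^{cs}}$, each extending beyond the closed cube. Choose them so that horizontal planes lie in $\mathcal C^u$, vertical planes lie in $\mathcal C^{cs}$, and
$$\mathcal C^u\subset\{|v|\le|u|/2\},\qquad \mathcal C^{cs}\subset\{|u|\le|v|/2\}.$$
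Let $\{a\}$ be a subordinate smooth partition of unity. For each $a$, let $0\le\tilde a\le1$ be smooth, compactly supported in the same chart, and equal to $1$ near $\operatorname{supp}a$.

Fix a smooth compactly supported probability density $\kappa$ on $\mathbb R^d$, and let $\kappa_r=r^{-d}\kappa(\cdot/r)$. For small $r$ and $\xi\in\mathbb Z^d$ define
$$S_rF=\sum_a a\cdot\big((\tilde aF)*\kappa_r\big),\qquad \widehat F_a(\xi)=(2\pi)^{-d}\int\tilde aF\,e^{-i\xi\cdot x}dx .$$
The operator $S_r$ is positive, fixes constants, and has an integral kernel bounded by $Cr^{-d}$. Put
$$\mathcal T(r)=\{S_rF:\ F\text{ Borel},\ |F|\le1\}.$$
Every $\psi\in\mathcal T(r)$ satisfies $|\psi|\le1$ and $\|\psi\|_{C^R}\le Cr^{-R}$.

Call $\xi=(\xi_u,\xi_v)\ne0$ *vertical* if $|\xi_v|\ge|\xi_u|$, and *horizontal* otherwise.

### 3.2. A source of ergodicity

The next proposition is the mechanism of [ABW], in a form that survives our perturbations.

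**Proposition 2.** *There are a $C^{R+3}$ map $f_0\in\mathcal U$, a $C^1$-neighborhood $\mathcal U_0\subset\mathcal U$ of $f_0$, and a compact set $K$ with the following properties.*

1. *$K$ is a finite union of $C^1$-embedded compact convex sets tangent to $\mathcal C^{cs}$.*
2. *Let $g\in\mathcal U_0$ be $C^2$, with $g=f_0$ and $Dg=Df_0$ on $K$. Then for every $p\ge1$, each $g^p$-invariant set either contains $G_g$ or is disjoint from $G_g$, modulo null sets.*

*Proof.* If $f_*$ is Anosov, take a smooth Anosov $f_0$ by [Z] and $K=\varnothing$. All powers of a $C^2$ volume-preserving Anosov map are ergodic.

Otherwise we use three known facts.

(i) Accessibility holds on an open dense set of partially hyperbolic symplectomorphisms [DW, ACW2]. By Brin's theorem, almost every orbit of an accessible $C^2$ volume-preserving map is dense [ABW, §3.2].

(ii) A $C^2$ partially hyperbolic map has invariant sets $CB^+$ and $CB^-$ of forward and backward center bunched points, saturated by stable and unstable leaves respectively. Suppose $X$ is essentially saturated by both foliations, and let $\hat X$ be its set of density points. Then $\hat X\cap CB^+$ is stable-saturated and $\hat X\cap CB^-$ is unstable-saturated. In the symplectic case, a Lyapunov regular point lies in $CB^+\cap CB^-$ if twice its top center exponent is less than its least unstable exponent [ABW, §2].

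(iii) For a dense set of maps $f_0\in\mathcal U$, of class $C^{R+3}$, an iterate has the form
$$f_0^\ell(x_u,x_c,x_s)=(L_ux_u,\Theta(x_c),L_sx_s)$$
in a chart. Here the three factors give the partially hyperbolic splitting along a closed center polydisk $D$, the map $\Theta$ preserves $D$ and is weakly mixing on it, and $D\subset CB^+$.

Fact (iii) is the construction of [ABW, §3.3]. The lemma there records only $C^2$ regularity and ergodicity. However, the map $\Theta$ constructed there is a product of weakly mixing Anosov–Katok maps. The construction starts from a periodic point with simple center eigenvalues of modulus one, which persists under smoothing by [Z], and its pasting lemma preserves $C^r$ regularity.

Choose such an $f_0$ in an open set $\mathcal U_0\subset\mathcal U$ of accessible maps. Let $\Sigma=\{0\}\times D\times B^s$, where $B^s$ is a small closed ball with $L_sB^s\subset B^s$. Put $K=\bigcup_{0\le i<\ell}f_0^i(\Sigma)$. This set is forward invariant and tangent to $E^{cs}$. For $g$ as in the statement, the derivatives along forward orbits in $K$ are unchanged. So the fibers $\{0\}\times\{x_c\}\times B^s$ lie in stable leaves of $g$, and $\Sigma\subset CB^+$ for $g$.

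Let $X$ be $g^p$-invariant with $m(X\cap CB^-)>0$. By the Hopf argument, $X$ is essentially saturated by both foliations. By (i) applied to $g^p$, the set $\hat X\cap CB^-$ has positive measure in every nonempty open set. It is unstable-saturated, so by absolute continuity it meets the transversal $\Sigma$ in positive measure. By (ii), $\hat X\cap D$ has positive measure in $D$. Since $\Theta^p$ is ergodic, it has full measure in $D$.

This cannot hold for both $X$ and its complement, so one of the two is null in $CB^-$. Finally, $G_g\subset CB^-$ modulo null sets, by (C2), (ii) and $2\lambda<\chi$. ∎

### 3.3. Measures that are smooth along unstable leaves

Through §6, $g$ ranges over a $C^{R+3}$-bounded subset of $\mathcal U$. We use the following standard facts, with uniform constants [HPS, PS].

- Unstable leaves are uniformly $C^{R+2}$.
- On unit unstable balls, the maps $g^{-n}$, $n\geq 0$, have bounded derivatives up to order $R$. Their Jacobians, divided by their values at the center, are bounded in $C^R$ and bounded below.
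- In foliation boxes, the conditional measures of $m$ on unstable plaques have positive, uniformly $C^R$ densities.

For a finite positive measure $\nu$, let $\|\nu\|_*\in[0,\infty]$ be the infimum of $\int\|q_s\|_{C^R}\,d\pi(s)$ over all representations
$$\nu=\int q_s\,\mathrm{Leb}_{W_s}\,d\pi(s),$$
where $W_s$ is a unit unstable ball and $q_s\ge0$ is compactly supported in $W_s$. Note that $\nu(M)\le C\|\nu\|_*$.

Let $\mathcal B$ be the $g$-invariant $\sigma$-algebra of sets that agree modulo null sets with a union of plaques in each unstable foliation box. Write $m_A=m(\cdot\mid A)$.

**Lemma 3.**

- (a) $\|g^n_*\nu\|_*\le C\|\nu\|_*$ *for $n\geq0$. Multiplication by $w\ge0$ increases $\|\nu\|_*$ by a factor at most $C$ times the leafwise $C^R$ norm of $w$.*
- (b) $\|m_A\|_*\le C$ *for every $A\in\mathcal B$ of positive measure.*
- (c) $|\nu(ae^{i\xi\cdot x})|\le C\|\nu\|_*|\xi|^{-R}$ *for horizontal $\xi$.*

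*Proof.* (a) Cut $g^n_*(q\,\mathrm{Leb})$ by a uniformly $C^R$ partition of unity on the leaf, subordinate to unit balls $W_j$ of bounded overlap. The $j$-th density has norm at most $C\|q\|_{C^R}\mathrm{Leb}(g^{-n}W_j)$. The relevant sets $g^{-n}W_j$ have bounded overlap and lie in a ball of bounded radius, so the norms sum to at most $C\|q\|_{C^R}$. The second assertion is the Leibniz rule.

(b) Use a partition of unity subordinate to foliation boxes. Restricting to $A$ changes only the transverse measures.

(c) In the chart, leaves are locally graphs over $u$ of slope at most $1/2$. Along such a graph, the derivative of $\xi\cdot x$ in the direction $\xi_u/|\xi_u|$ is at least $|\xi|/3$. Integrate by parts $R$ times. ∎

Call a $C^R$ function $F$ **$r$-admissible** if $|F|\le1$ and
$$\sum_a\ \sum_{\xi\text{ vertical},\ |\xi|>r^{-\beta}}|\widehat F_a(\xi)|\le r^{1/2}.$$
For such $F$ we have
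$$|\nu(F)-\nu(S_rF)|\le C\|\nu\|_*\,r^{1/2}.\tag{2}$$
To see this, expand
$$F-S_rF=\sum_{a,\xi}(1-\hat\kappa(r\xi))\,\widehat F_a(\xi)\,a\,e^{i\xi\cdot x},$$
where $\hat\kappa$ is the Fourier transform with $\hat\kappa(0)=1$. The terms with $|\xi|\le r^{-\beta}$ sum to at most $Cr^{1-\beta(d+1)}=Cr^{1/2}$ in absolute value. The remaining vertical terms are controlled by admissibility. The remaining horizontal terms are controlled by Lemma 3(c) and
$$\sum_{|\xi|>r^{-\beta}}|\xi|^{-R}\le Cr^{12d+2}.\tag{3}$$

## 4. An oscillatory integral along orbits

For a function $A$ on a power of $M$, let $\|A\|_{C^R}$ be the largest supremum norm of its partial derivatives of order at most $R$ in product charts.

**Lemma 4.** *Let $F(z)=A(z,gz,\dots,g^nz)$ and $h\geq0$. Suppose that $F$ vanishes wherever $\varphi_n>h$. Then, for vertical $\xi$,*
$$|\widehat F_a(\xi)|\le C\big((n+1)e^h\big)^Q\,\|A\|_{C^R}\,|\xi|^{-R}.$$

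*Proof.* The case $n=0$ is ordinary integration by parts, so let $n\ge1$. Write $z_k=g^kz$. Call a quantity *tame* if it is bounded by $C((n+1)e^h)^Q$ on the support of $F$. After inserting a partition of unity at time $n$, we may assume that $z_0$ and $z_n$ lie in fixed charts.

Let $T_k\subset T_{z_k}M$ be the pullback of the vertical plane at $z_n$. By (C1), $T_k\subset\mathcal C^{cs}$. Let $X(z)$ be the vector in $T_0$ whose $v$-component is $e=\xi_v/|\xi_v|$. Then
$$|\xi\cdot X|\ge|\xi_v|/2\ge|\xi|/3 .$$
We will integrate by parts along $X$, so only derivatives along $X$ need to be estimated.

Near a given point, choose charts at the intermediate times. Write $T_k=\{(P_kb,b)\}$, with $\|P_k\|\le1/2$. Let $B_k$ be the matrix of $Dg:T_k\to T_{k+1}$ in the $v$-coordinates. Then
$$P_n=0,\quad P_k=\Gamma_k(z_k,P_{k+1}),\qquad b_0=e,\quad b_{k+1}=B_kb_k,\qquad Xz_k=(P_kb_k,b_k).$$
The graph transforms $\Gamma_k$ and the matrices $B_k=B_k(z_k,P_k)$ have uniformly bounded derivatives up to order $R$ in their arguments. The inverses $B_k^{-1}$ are uniformly bounded.

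By (C2) and $\varphi\ge0$,
$$\|B_{k-1}\cdots B_j\|\le Ce^h\qquad(0\le j<k\le n).\tag{4}$$
Let $\Lambda_k=\partial_P\Gamma_k$. The composition $\Lambda_j\cdots\Lambda_{k-1}$ is the map
$$\dot P\mapsto N_{j,k}^{-1}\,\dot P\,B_{k-1}\cdots B_j,$$
where $N_{j,k}:TM/T_j\to TM/T_k$ is induced by $Dg^{k-j}$ and the quotients are identified with horizontal planes. Horizontal vectors are expanded and stay uniformly transverse to $\mathcal C^{cs}$, so $\|N_{j,k}^{-1}\|\le C$. Therefore
$$\|\Lambda_j\cdots\Lambda_{k-1}\|\le Ce^h.\tag{5}$$

We claim that $X^lz_k$, $X^lP_k$ and $X^lb_k$ are tame for $0\le l\le R$. For $l=0$ this follows from (4). Assume it for all orders below $l$.

- The formula for $Xz_k$ shows that $X^lz_k$ is tame.
- Next, $X^lP_k=\Lambda_kX^lP_{k+1}+(\text{tame})$ and $X^lP_n=0$. By (5), $X^lP_k$ is tame.
- Finally, $X^lb_{k+1}=B_kX^lb_k+(\text{tame})$ and $X^lb_0=0$. By (4), $X^lb_k$ is tame.

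The exponents produced by this induction depend only on $l$. This proves the claim.

Now use the $u$-coordinate $u_n$ of $z_n$ and the $v$-coordinate $v_0$ of $z_0$ as local coordinates. In them, $X$ is constant. Since $g$ preserves $m$,
$$dm=\sigma(z_n)\,|\det(B_{n-1}\cdots B_0)|\,du_n\,dv_0,$$
where $\sigma$ is the density of $m$ in the final chart. Thus
$$\operatorname{div}_mX=X\Big(\log\sigma(z_n)+\sum_{k<n}\log|\det B_k|\Big).$$
This function and its first $R-1$ derivatives along $X$ are tame. Integrating by parts $R$ times, using $e^{-i\xi\cdot x}=i(\xi\cdot X)^{-1}X(e^{-i\xi\cdot x})$, proves the lemma. ∎

Fix a smooth $\zeta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Define the cutoff
$$\zeta_n(z)=\zeta\big(\varphi_n(z)/(\lambda n)\big).$$

## 5. The random perturbation

### 5.1. Construction

A *dyadic* integer is a power of $2$. For large dyadic $n$, put $\rho=\rho_n=e^{-\lambda n}$. Let $\mathcal N_n$ be a maximal $\rho$-separated subset of $\{x:\operatorname{dist}(x,K)\ge10\rho\}$.

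For $p\in\mathcal N_n$, choose Hamiltonian vector fields $V_{p,1},\dots,V_{p,d}$ that are supported in $B(p,4\rho)$, equal the coordinate fields of a Darboux chart on $B(p,3\rho)$, and have $C^l$ norms $O(\rho^{-l})$. They are obtained by cutting off affine Hamiltonians vanishing at $p$, in a fixed finite Darboux atlas.

Let $t_{n,p}\in\mathbb R^d$ be independent random vectors with a fixed smooth density $\vartheta$ supported in the unit ball. Let $h_n$ be the time-one map of
$$\rho_n^{R+5}\sum_{p\in\mathcal N_n}\sum_{k=1}^d(t_{n,p})_k\,V_{p,k}.$$
The supports have bounded overlap, so $h_n$ is $O(\rho_n)$-close to the identity in $C^{R+4}$. Hence
$$g=f_0\circ h_{n_*}\circ h_{2n_*}\circ h_{4n_*}\circ\cdots$$
converges and defines a $C^{R+3}$-bounded family of symplectomorphisms. Fix $n_*$ so large that the family lies in $\mathcal U_0$. Each $h_n$ is the identity near $K$, so Proposition 2 applies to every member of the family.

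Freeze all parameters except one, $t=t_{n,p}$, and write $g_t$ for the resulting map. For large $n$ we have:

- **(P1)** $g_t=g_0$ outside $B(p,5\rho)$.
- **(P2)** For $x\in B(p,2\rho)$, the random point $g_t(x)$ has a density $k(x,w)$ with respect to $dm(w)$. Its $x$-derivatives up to order $R$ are at most $C\rho^{-Q}$.

Indeed, $h_n$ and all the finer perturbations together move points by $o(\rho)$, which gives (P1). For (P2), the variational equation gives
$$\partial_th_n=\rho^{R+5}\big(I+O(\rho^{R+4})\big)$$
at the relevant points, in the Darboux chart. So $t\mapsto g_t(x)$ embeds the ball $|t|<2$. Its inverse $t(x,w)$ has derivatives up to order $R+1$ bounded by $C\rho^{-Q}$. The density is $\vartheta(t(x,w))\,|\mathrm{Jac}_w\,t(x,w)|$, extended by zero.

### 5.2. Most pairs of orbits have an isolated time

Given $y,z\in M$, write $y_k=g^ky$ and $z_k=g^kz$. Call $j\in[0,n)$ *isolated* if $z_j$ is at distance at least $10\rho_n$ from $K$, from all $y_k$ with $0\le k<n$, and from all $z_k$ with $0\le k<n$, $k\neq j$.

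**Lemma 5.** *For every $g$ in the family and every $y\in M$,*
$$m\{z:\text{no time is isolated}\}\le Ce^{-\chi n/4}.$$

It is essential that this exponent does not depend on $\lambda$.

*Proof.* We may assume that $n$ is large. Call $j$ *repeated* if $z_j$ is within $20\rho$ of $K$, of some $y_k$, or of some $z_k$ with $k<j$.

Suppose no time is isolated. Each non-repeated $j$ then has a partner $k>j$ with $\operatorname{dist}(z_j,z_k)<10\rho$, and this $k$ is repeated. Two non-repeated times cannot share a partner, since the later one would be repeated. So at least $n/2$ times are repeated.

At a repeated time, $z_j$ lies in one of at most $2n+C$ sets $Z$ of the following types:

- the $20\rho$-neighborhood of one of the pieces of $K$;
- a ball $B(y_k,20\rho)$;
- a set $\{x:\operatorname{dist}(x,g^{-l}x)<20\rho\}$, with $1\le l\le n$.

There is a uniform $\delta_0>0$ such that each $Z$ meets each unstable $\delta_0$-ball in a set of diameter at most $C\rho$. For the first type this follows from transversality of the cones, and for the second it is clear. For the third, let $x,x'$ lie in the intersection and let $d_u$ be leaf distance. If $\delta_0$ is small, then
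$$e^{-\chi/2}d_u(x,x')\le\operatorname{dist}(x,x')\le40\rho+e^{-\chi}d_u(x,x'),$$
so $d_u(x,x')\le C\rho$.

Let $s=\lceil\lambda n/\chi\rceil$, so that $e^{-\chi s}\le\rho$. We claim that, for sets $Z_1,\dots,Z_J$ of these types and times $j_1<\dots<j_J$ with gaps at least $s$,
$$m\Big(\bigcap_{i=1}^J g^{-j_i}Z_i\Big)\le(C\rho)^J.\tag{6}$$
Put $E_J=Z_J$ and $E_i=Z_i\cap g^{-(j_{i+1}-j_i)}E_{i+1}$. Let $e_i$ be the supremum of $\mathrm{Leb}(\Delta\cap E_i)$ over unstable $\delta_0$-balls $\Delta$. Then $e_J\le C\rho$.

The set $\Delta\cap Z_i$ lies in a leaf ball of radius $C\rho$. Cover the image of this ball under $g^{j_{i+1}-j_i}$ by $\delta_0$-balls of bounded overlap, centered in the image. Their preimages have diameter $O(\rho)$, so they all lie in a leaf ball of radius $O(\rho)$. Bounded distortion gives $e_i\le C\rho\,e_{i+1}$. Since $m(E_1)\le Ce_1$, this proves (6).

Take $J=\lfloor\chi/(3\lambda)\rfloor$, which does not depend on $n$. For large $n$, any set of at least $n/2$ times contains $J$ times with gaps at least $s$. Summing (6) over the choices of times and sets gives the bound $(Cn^2\rho)^J$. This is at most $Ce^{-\chi n/4}$, because $\lambda J\ge\chi/3-\lambda>\chi/4$. ∎

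### 5.3. The second moment

**Lemma 6.** *Let $\Phi$ be a non-random Borel function with $|\Phi|\le1$, and let $F=\zeta_n\cdot\Phi\circ g^n$. For large dyadic $n$ and vertical $\xi$,*
$$\mathbb E|\widehat F_a(\xi)|^2\le Ce^{-\chi n/4}+Ce^{Q\lambda n}|\xi|^{-R},$$
*uniformly in $\Phi$.*

*Proof.* Write $|\widehat F_a(\xi)|^2$ as a double integral over initial points $(y,z)$.

For $p\in\mathcal N_n$, choose smooth functions $\alpha_p,\alpha'_p:M\to[0,1]$ with $C^l$ norms $O(\rho^{-l})$. Require $\alpha_p$ to equal $1$ on $B(p,\rho)$ and be supported in $B(p,2\rho)$. Require $\alpha_p'$ to equal $1$ on $B(p,5\rho)$ and be supported in $B(p,6\rho)$. For $0\le j<n$, define a function of two arbitrary sequences $(y_k),(z_k)$ by
$$\theta_{j,p}=\alpha_p(z_j)\prod_{k<n,\ k\ne j}(1-\alpha'_p(z_k))\prod_{k<n}(1-\alpha_p'(y_k)).$$

Order the pairs $(j,p)$. Let $\tilde\theta_{j,p}$ be $\theta_{j,p}$ times the product of $1-\theta_{j',p'}$ over all earlier pairs. There are at most $Cn\rho^{-d}$ pairs and every factor takes values in $[0,1]$, so
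$$\|\tilde\theta_{j,p}\|_{C^R}\le Ce^{Q\lambda n}.$$
The sum $\sum\tilde\theta_{j,p}=1-\prod(1-\theta_{j,p})$ lies in $[0,1]$, and equals $1$ whenever some time is isolated. By Lemma 5, inserting this sum changes the double integral by at most $Ce^{-\chi n/4}$.

Consider the term containing $\tilde\theta_{j,p}$, and freeze all parameters except $t=t_{n,p}$. In this term we may replace the $g_t$-orbit of $y$ by its $g_0$-orbit, and the $g_t$-orbit of $z$ by
$$z,\ g_0z,\ \dots,\ g_0^jz,\ w,\ g_0w,\ \dots,\ g_0^{n-j-1}w,\qquad w=g_t(g_0^jz).$$
Indeed, if $\tilde\theta_{j,p}$ is nonzero on either the original or the new pair of sequences, then every point of that pair with index below $n$, except $z_j$, avoids $B(p,5\rho)$. By (P1), the two pairs then coincide.

By (P2), averaging over $t$ amounts to integrating against $k(g_0^jz,w)\,dm(w)$. Fix $y$ and $w$, and integrate in $z$ first. The factors $\Phi(g_0^ny)$ and $\Phi(g_0^{n-j-1}w)$ are now constants. The remaining amplitude is
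$$\zeta\Big(\frac1{\lambda n}\sum_{i<n}\varphi(z_i)\Big)\ \tilde\theta_{j,p}\ k(z_j,w),$$
regarded as a function of $(z_0,\dots,z_j)$. Its $C^R$ norm is at most $Ce^{Q\lambda n}$. Since $\varphi\geq0$, it vanishes when $\sum_{i<j}\varphi(z_i)>3\lambda n$.

Lemma 4, applied to $g_0$ and orbits of length $j$, bounds the $z$-integral by $Ce^{Q\lambda n}|\xi|^{-R}$. Integrate over $y$, $w$ and the frozen parameters, and sum over $(j,p)$. ∎

**Proposition 7.** *For almost every $g$, the following holds for all large dyadic $n$: for every $\psi\in\mathcal T(r_{2n})$, the function $\zeta_n\cdot\psi\circ g^n$ is $r_n$-admissible.*

*Proof.* Put $r=r_n$, so that $r_{2n}=r^2$, and let $F=\zeta_n\cdot\psi\circ g^n$. All frequencies in this proof are vertical.

Lemma 4 and the choice of $\lambda$ give $|\widehat F_a(\xi)|\le Cr^{-1-2R}|\xi|^{-R}$. So the frequencies $|\xi|>r^{-4}$ contribute at most $Cr^{2R-4d-1}\le Cr$.

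For $|\xi|>r^{-\beta}$, the bound in Lemma 6 is at most $Cr^{12d+2}$, by the choices of $c$, $R$ and $\lambda$. Let $s(x,x')\le Cr^{-2d}$ be the kernel of $S_{r^2}$ with respect to $m$, and put $F^{x'}=\zeta_n\cdot s(g^n(\cdot),x')$. Then
$$\sup_{\psi\in\mathcal T(r^2)}|\widehat F_a(\xi)|\le\int|\widehat{F^{x'}_a}(\xi)|\,dm(x').$$
By Lemma 6, the right side has expectation at most $Cr^{-2d}r^{6d+1}$. Its sum over $a$ and over $r^{-\beta}<|\xi|\le r^{-4}$ therefore has expectation at most $Cr$. By Markov's inequality and the Borel–Cantelli lemma, almost surely this sum is at most $\frac12r_n^{1/2}$ for all large dyadic $n$. ∎

## 6. Orbits starting on an unstable leaf

Fix $g$ as in Proposition 7, and write $G=G_g$. This section proves the following.

**Proposition 8.** *There is a set of points $x$, of measure greater than $1-\varepsilon$, such that every absolutely continuous probability measure $\nu$ on the unstable ball $W^u(x,1)$ satisfies*
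$$\limsup_{L\to\infty}\mathcal W^g_L(\nu,m)\le12\varepsilon .$$

### 6.1. From exponentially small scales to a fixed scale

For dyadic $n\ge n_0$, put
$$w_n=\prod_{k\text{ dyadic},\ n_0\le k<n}\zeta_k\circ g^k .$$
Then $0\le w_n\le1$. Also $w_n=1$ on $G$, because $\varphi_k\circ g^k\le\varphi_{2k}\le2\lambda k$ there.

**Lemma 9.** *There are numbers $\eta(n_0)$, tending to $0$ as $n_0\to\infty$, with the following property. Let $n\ge n_0$ be large dyadic integers, and let $F$ be $r_n$-admissible or belong to $\mathcal T(r_n)$. Then there is $\psi\in\mathcal T(r_{n_0})$ such that, for all $\nu$,*
$$|\nu(w_n\cdot F\circ g^n)-\nu(\psi\circ g^{n_0})|\le\eta(n_0)\|\nu\|_* .$$

*Proof.* The functions $\varphi\circ g^{-j}$, $j\ge0$, have uniformly bounded leafwise $C^R$ norms, and so do their averages. Hence $w_k\circ g^{-k}$ has leafwise $C^R$ norm at most $C(1+\log k)^R\le Ck$. By Lemma 3(a), the measures $\nu_k=g^k_*(w_k\nu)$ satisfy $\|\nu_k\|_*\le Ck\|\nu\|_*$.

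Put $\psi_n=S_{r_n}F$ in the admissible case and $\psi_n=F$ in the other. For dyadic $k=n/2,n/4,\dots,n_0$, define
$$\psi_k=S_{r_k}(\zeta_k\cdot\psi_{2k}\circ g^k)\in\mathcal T(r_k).$$
We have $\nu_{2k}(\psi_{2k})=\nu_k(\zeta_k\cdot\psi_{2k}\circ g^k)$. By Proposition 7 and (2), this differs from $\nu_k(\psi_k)$ by at most $Ck\,r_k^{1/2}\|\nu\|_*$. The same bound with $k=n$ holds for $|\nu_n(F)-\nu_n(\psi_n)|$.

Take $\psi=\psi_{n_0}$ and $\eta(n_0)=C\sum_{k\ge n_0}k\,r_k^{1/2}$. ∎

For fixed $n_0$, the family $\mathcal E(n_0)=\{\psi\circ g^{n_0}:\psi\in\mathcal T(r_{n_0})\}$ is precompact in $C^0(M)$.

### 6.2. A large atom

**Lemma 10.** *The $\sigma$-algebra $\mathcal B$ has a $g$-invariant atom $A_0$ containing $G$, modulo null sets.*

*Proof.* Suppose the nonatomic part of $\mathcal B$ has measure at least $1/2$. By Lemma 3(b), we can fix $n_0$ so that the error in Lemma 9 is at most $0.01$ for every $m_A$, $A\in\mathcal B$. By precompactness, there is $k$ such that among any $k$ probability measures, two agree within $0.01$ on $\mathcal E(n_0)$.

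Divide the nonatomic part into sets $A_1,\dots,A_{2k}\in\mathcal B$ of equal measure. For each dyadic $n\geq n_0$, the average of $m_{g^{-n}A_i}(M\setminus G)$ over $i$ is at most $0.02$, by (1). So at least $k$ of these numbers are at most $0.04$. Two of the corresponding measures agree within $0.01$ on $\mathcal E(n_0)$. For these two indices $i\ne i'$, Lemma 9 gives
$$|m_{A_i}(F)-m_{A_{i'}}(F)|\le2(0.04+0.01)+0.01\qquad\text{for all }F\in\mathcal T(r_n).$$
But $S_{r_n}1_{A_i}\to1_{A_i}$ in $L^1$. With $F=S_{r_n}1_{A_i}$, the left side tends to $1$ for each of the finitely many pairs $i\neq i'$. This is a contradiction.

Thus the atoms have total measure greater than $1/2$, and some atom $A_0$ meets $G$ in positive measure. The map $g$ permutes the finitely many atoms of measure $m(A_0)$, so $A_0$ is invariant under a power of $g$. By Proposition 2, $A_0\supset G$. Since $m(A_0)>1/2$, the atom is $g$-invariant. ∎

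Write $m_0=m_{A_0}$. Then $\mathrm{TV}(m_0,m)<\varepsilon$ and $m_0(G)>1-\varepsilon$.

**Lemma 11.** *There is a sequence $T_l\to\infty$ such that, for almost every $x\in A_0$ and every absolutely continuous probability $\nu$ on $W^u(x,1)$, we have $g^{T_l}_*\nu\to m_0$ weakly.*

*Proof.* Let $\mathcal Q$ be a finite partition with small diameter and null boundary. Let $\mathcal Q^u$ be the measurable partition obtained by cutting its elements along local unstable leaves. For a continuous function $b$, put $H=(b-m_0(b))1_{A_0}$. Since $A_0$ is an atom, $\mathbb E(H|\mathcal B)=0$.

The functions $H_T=\mathbb E(H|g^T\mathcal Q^u)$ are uniformly bounded. Almost every point is interior, in its leaf, to its $\mathcal Q^u$-atom. So for any fixed radius, the atom of $g^T\mathcal Q^u$ at $x$ contains the unstable ball of that radius around $x$, except on a set whose measure tends to zero. Every weak $L^2$ limit of $H_T$ is therefore $\mathcal B$-measurable. It follows that
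$$\|\mathbb E(H\circ g^T|\mathcal Q^u)\|_2^2=\|H_T\|_2^2=\langle H_T,H\rangle\longrightarrow0 .$$

Take a countable dense set of functions $b$, and a sequence of partitions $\mathcal Q$ with diameters tending to zero. A diagonal argument gives a sequence $T_l$ along which all these conditional expectations converge to zero almost everywhere. So the conclusion holds for the conditional measure on $\mathcal Q^u(y)$, for each of these partitions and almost every $y\in A_0$.

For almost every $x\in A_0$, leafwise almost every point near $W^u(x,1)$ is such a point $y$. The conditional measures have uniformly continuous positive densities on sets of diameter tending to zero. Hence their convex combinations approximate in total variation every absolutely continuous probability on $W^u(x,1)$. ∎

### 6.3. Proof of Proposition 8

Let $x$ and $\nu$ be as in Lemma 11. By approximation in total variation, we may assume that $\nu$ has a compactly supported $C^R$ density. Then $\sup_T\|g^T_*\nu\|_*<\infty$.

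Choose $n_0$ so that the error in Lemma 9 is at most $\varepsilon$ for $m_0$ and for all $g_*^T\nu$. Then choose $T$ so that $\nu'=g^T_*\nu$ and $m_0$ agree within $\varepsilon$ on $\mathcal E(n_0)$. For large $L$, let $n$ be the dyadic integer with $\varepsilon L/2<n\le\varepsilon L$.

Consider a function $M^L\to[-1,1]$ that is $1$-Lipschitz for the averaged metric. Apply $S_\sigma$ in each variable, with $\sigma$ small and fixed. This changes the function by at most $\varepsilon$. The result $\Psi$ satisfies $|\Psi|\le1$, and $\|\Psi\|_{C^R}$ is bounded independently of $L$ and of the original function. Write $\Psi_g(z)=\Psi(z,\dots,g^{L-1}z)$.

We have $L<2n/\varepsilon$. By Lemma 4, (3) and the choice of $\lambda$, the Fourier sum in the definition of $r_n$-admissibility for $\zeta_L\Psi_g$ is at most
$$Ce^{Q\lambda n/\varepsilon}r_n^{12d+2}\le Cr_n .$$
So $\zeta_L\Psi_g$ is $r_n$-admissible for large $L$, uniformly in $\Psi$.

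Put $w=w_n\cdot\zeta_L\circ g^n$. Lemma 9 gives
$$|\nu'(w\cdot\Psi_g\circ g^n)-m_0(w\cdot\Psi_g\circ g^n)|\le3\varepsilon .$$
Since $n\le L$, we have $w=1$ on $G$, so $m_0(1-w)\le\varepsilon$. Taking $\Psi=1$ gives $\nu'(1-w)\le4\varepsilon$. Removing the weight, we obtain
$$|g^n_*\nu'(\Psi_g)-m_0(\Psi_g)|\le8\varepsilon .$$
By Kantorovich duality, $\mathcal W^g_L(g^{T+n}_*\nu,m_0)\le10\varepsilon$.

Replacing $m_0$ by $m$ costs at most $\varepsilon$. Pulling a coupling back by $g^{T+n}$ costs at most $(T+n)/L\le\varepsilon+o(1)$. This proves the proposition. ∎

## 7. Passing to a $C^1$-neighborhood

**Proposition 12.** *Let $g\in\mathcal U$ be $C^2$ and let $\gamma>0$. Suppose that for all $x$ in a set of measure greater than $1-\gamma$, every absolutely continuous probability $\nu$ on $W^u(x,1)$ satisfies $\limsup_L\mathcal W^g_L(\nu,m)\le\gamma$. Then every volume-preserving $f$ sufficiently $C^1$-close to $g$ is $10\gamma$-block independent.*

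*Proof.* **Step 1: choices depending on $g$.** Choose a small $\delta<\gamma$ such that, for all $x$ and $L$, the logarithm of the Jacobian of $g^{-L}$ along $W^u(x,4\delta)$ oscillates by less than $\gamma^2/2$.

Take a finite partition $\mathcal P$ with piecewise smooth boundary and diameter less than $\delta$. Assign to each element a chart containing it, with a margin much larger than $\delta$. Choose $\sigma>0$ with
$$\sum_{i\ge0}m\{x:\operatorname{dist}(x,\partial\mathcal P)\le2\sigma e^{-\chi i}\}<\gamma.\tag{7}$$

An *$\alpha$-disk at $x$* is a relatively compact intrinsic ball of radius $4\delta$, centered at $x$, in a $C^1$ submanifold whose tangent spaces are $\alpha$-close to $E^u_g$. For such a disk $W$, let $\mathcal F(W)$ be the set of probability measures proportional to $q\,\mathrm{Leb}_W$, where $q:W\to[0,1]$ is $\sigma^{-1}$-Lipschitz, has maximum $1$, and is supported within distance $3\delta$ of $x$. This set is compact in total variation.

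We use the following compactness property. Suppose $W_i$ is an $\alpha_i$-disk at $x_i$, with $\alpha_i\to0$ and $x_i\to x$. By the Arzelà–Ascoli theorem and unique integrability of $E^u_g$, the disks converge in $C^1$ to $W^u(x,4\delta)$. Every sequence $\nu_i\in\mathcal F(W_i)$ then has a subsequence converging weakly to an element of $\mathcal F(W^u(x,4\delta))$.

In particular, the function
$$e_L(x)=\max\{\mathcal W^g_L(\nu,m):\nu\in\mathcal F(W^u(x,4\delta))\}$$
is upper semicontinuous. By hypothesis and compactness in total variation, $\limsup_Le_L\le\gamma$ on a set of measure greater than $1-\gamma$. Fix $L$ and a compact set $Z$ with
$$2\delta e^{-\chi L}<\sigma,\qquad m(Z)>1-2\gamma,\qquad e_L<2\gamma\ \text{ on }Z .$$

By the compactness property, there are $\alpha>0$ and a $C^1$-neighborhood of $g$ in which every $f$ satisfies (C1) and the following.

- **(a)** $\mathcal W^f_L(\nu,m)<3\gamma$ whenever $W$ is an $\alpha$-disk at a point of $Z$ and $\nu\in\mathcal F(W)$.
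- **(b)** On every $\alpha$-disk, the logarithm of the Jacobian of $f^{-L}$ oscillates by less than $\gamma^2$.
- **(c)** For all large $k$, the $f^k$-image of every disk of dimension $\dim E^u$ tangent to $\mathcal C^u$ has tangent spaces $\alpha$-close to $E^u_g$.

Fix such a volume-preserving $f$, and $j_0$ such that (c) holds for $k\ge j_0L$.

**Step 2: a filtration.** Let $z$ have law $m$. Let $D(z)$ be the horizontal disk through $z$ in the chart assigned to $\mathcal P(z)$. Put $D_j=f^{jL}D(z)$ and
$$\Xi_j=\{x\in D_j:\ f^{-i}x\in\mathcal P(f^{jL-i}z)\ \text{ for }0\le i\le jL\}.$$
The sets $f^{-jL}\Xi_j$ form a refining sequence of measurable partitions $\mathcal A_j$ of $M$.

Each $\Xi_j$ has diameter at most $2\delta$ in the intrinsic metric of $D_j$. This follows by induction, one iterate of $f$ at a time. Two points at intrinsic distance at most $2\delta$ have images at intrinsic distance $O(\delta)$. At this scale, intrinsic distance on a disk tangent to the narrow cone $\mathcal C^u$ is at most twice the ambient distance, and the ambient distance is less than $\delta$ within an element of $\mathcal P$.

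Thus, for $j\ge j_0$, the set $\Xi_j$ lies in an $\alpha$-disk centered at any of its points. The required ball exists in $D_j$ by expansion and the margin in the initial chart.

Let $\tau_j$ be the conditional law of $f^{jL}z$ given $\mathcal A_j$. Let $\pi_j$ be normalized Riemannian volume on $\Xi_j$. The partition $\mathcal A_{j+1}$ divides $\Xi_j$ into finitely many *cells*, of the form $f^{-L}\Xi_{j+1}$. Each cell has intrinsic diameter less than $\sigma$ and $d^f_L$-diameter at most $\delta$.

Let $p_j$ and $p_j'$ be the distributions on cells induced by $\tau_j$ and $\pi_j$. Put $\Delta_j=\mathrm{TV}(p_j,p'_j)$.

**Step 3: $p_j$ and $p'_j$ are close on average.** Write $p_j(z)$ and $p'_j(z)$ for the masses of the cell containing $f^{jL}z$. Let $V_j=\mathrm{Leb}(\Xi_j)$, and let $I_j$ be the Jacobian of $f^{-L}|D_{j+1}$ at $f^{(j+1)L}z$. By (b), for $j\ge j_0$,
$$p'_j(z)\ge e^{-\gamma^2}I_j\,V_{j+1}/V_j .$$

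The initial disks form smooth foliations, so $\tau_{j_0}\le C\pi_{j_0}$, with $C$ depending on $f$ and $j_0L$. Applying (b) on each block gives
$$\prod_{j=j_0}^{J-1}p_j(z)=\tau_{j_0}\big(f^{-(J-j_0)L}\Xi_J\big)\le Ce^{\gamma^2J}\,\frac{V_J}{V_{j_0}}\prod_{j=j_0}^{J-1}I_j .$$
Divide by $\prod p_j'(z)$. The volumes and Jacobians cancel. Taking logarithms and expectations yields
$$\sum_{j=j_0}^{J-1}\mathbb E\,D(p_j\|p'_j)\le2\gamma^2J+C .$$
By the inequalities of Pinsker and Jensen,
$$\limsup_{J\to\infty}\frac1J\sum_{j<J}\mathbb E\Delta_j\le\gamma.\tag{8}$$

**Step 4: the conditional law of the next block.** Let $j\ge j_0$. Coupling cell by cell gives
$$\mathcal W^f_L(\tau_j,\pi_j)\le\Delta_j+\delta.$$

Let $\partial_s$ be the set of points of $\Xi_j$ at intrinsic distance less than $s$ from $D_j\setminus\Xi_j$. If $f^{jL}z\in\partial_{2\sigma}$, then $f^{jL-i}z$ is within $2\sigma e^{-\chi i}$ of $\partial\mathcal P$ for some $i\geq0$. By (7) and the invariance of $m$,
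$$\mathbb E\,\tau_j(\partial_{2\sigma})\le\gamma.$$
Every cell meeting $\partial_\sigma$ is contained in $\partial_{2\sigma}$, so
$$\pi_j(\partial_\sigma)\le\tau_j(\partial_{2\sigma})+\Delta_j .$$

Put $q=\min\{1,\sigma^{-1}\operatorname{dist}_{D_j}(\cdot,D_j\setminus\Xi_j)\}$. If $\pi_j(\partial_\sigma)<1$, then $\max q=1$, and the probability proportional to $q\,\mathrm{Leb}$ is within $\pi_j(\partial_\sigma)$ of $\pi_j$ in total variation. If moreover $\Xi_j$ meets $Z$, then (a) applies to this probability. Therefore, in all cases,
$$\mathcal W^f_L(\pi_j,m)\le\pi_j(\partial_\sigma)+3\gamma+1_{\{\Xi_j\cap Z=\varnothing\}} .$$
The last event has probability at most $2\gamma$, since $f^{jL}z\in\Xi_j$. Combining these estimates gives
$$\mathbb E\,\mathcal W^f_L(\tau_j,m)\le2\,\mathbb E\Delta_j+7\gamma.\tag{9}$$

**Step 5: independent blocks.** On each atom of $\mathcal A_j$, choose measurably an optimal coupling of $\tau_j$ and $m$. It induces a joint law of a cell and a point of $M$. Given the cell containing $f^{jL}z$, draw $Y_j$ from the corresponding conditional law, using new independent randomness.

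The points $Y_0,\dots,Y_{j-1}$ depend only on $\mathcal A_j(z)$ and the earlier auxiliary randomness. Given these data, the next cell has law $p_j$, so $Y_j$ has law $m$. Hence the $Y_j$ are independent, each of law $m$.

Since cells have $d_L^f$-diameter at most $\delta$,
$$\mathbb E\,d^f_L(f^{jL}z,Y_j)\le\mathbb E\,\mathcal W^f_L(\tau_j,m)+\delta .$$
By (8) and (9), the averages of these quantities have upper limit at most $10\gamma$. ∎

## 8. Proofs of the theorems

**Proof of Theorem A.** Fix a reference metric. Let $\mathcal O_\gamma$ be the $C^1$-interior of the set of $\gamma$-block independent symplectomorphisms.

Take $f_*$ as in §3.1. By Propositions 7, 8 and 12, every neighborhood of $f_*$ contains a nonempty open set of maps that are $120\varepsilon$-block independent for the adapted metric. That metric was chosen before $\varepsilon$ and is equivalent to the reference metric. Since $\varepsilon$ is arbitrary, $f_*$ lies in the closure of every $\mathcal O_\gamma$.

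Hence each $\mathcal O_{1/k}$ meets the open set of partially hyperbolic symplectomorphisms in an open dense subset. By Lemma 1, a generic partially hyperbolic symplectomorphism is Bernoulli. By [B], its center exponents vanish almost everywhere.

The dichotomy of [ACW2] now shows that a generic symplectomorphism satisfies alternative 1 or alternative 2. They exclude each other, since partial hyperbolicity gives nonzero exponents. ∎

**Proof of Theorem B.** Run the same argument in the space of volume-preserving Anosov diffeomorphisms, with $E^c=0$. Proposition 2 holds with $K=\varnothing$, using Avila's smoothing theorem [A] in place of [Z].

The only other use of the symplectic form was the choice of the fields $V_{p,k}$. Take them to be divergence free instead: in a volume-preserving chart, cut off an affine stream function for the $k$-th coordinate field in a coordinate two-plane containing that direction. All estimates are unchanged. So for every $\gamma>0$, an open dense set of volume-preserving Anosov maps is $\gamma$-block independent, and Lemma 1 applies. ∎

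## References

- **[A]** A. Avila, *On the regularization of conservative maps*, Acta Math. 205 (2010).
- **[ABW]** A. Avila, J. Bochi, A. Wilkinson, *Nonuniform center bunching and the genericity of ergodicity among $C^1$ partially hyperbolic symplectomorphisms*, Ann. Sci. Éc. Norm. Supér. 42 (2009); arXiv:0812.1540.
- **[ACW1]** A. Avila, S. Crovisier, A. Wilkinson, *Diffeomorphisms with positive metric entropy*, Publ. Math. IHÉS 124 (2016); arXiv:1408.4252.
- **[ACW2]** A. Avila, S. Crovisier, A. Wilkinson, *Symplectomorphisms with positive metric entropy*, Proc. London Math. Soc. (2022); arXiv:1904.01045.
- **[B]** J. Bochi, *$C^1$-generic symplectic diffeomorphisms: partial hyperbolicity and zero center Lyapunov exponents*, J. Inst. Math. Jussieu 9 (2010); arXiv:0801.2960.
- **[DKR]** D. Dolgopyat, A. Kanigowski, F. Rodriguez Hertz, *Exponential mixing implies Bernoulli*, Ann. of Math. 199 (2024).
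- **[DW]** D. Dolgopyat, A. Wilkinson, *Stable accessibility is $C^1$ dense*, Astérisque 287 (2003).
- **[G]** N. Gourmelon, *Adapted metrics for dominated splittings*, Ergodic Theory Dynam. Systems 27 (2007).
- **[GTW]** E. Glasner, J.-P. Thouvenot, B. Weiss, *On some generic classes of ergodic measure preserving transformations*, Trans. Moscow Math. Soc. 82 (2021).
- **[HPS]** M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.
- **[K]** A. Katok, *Smooth non-Bernoulli K-automorphisms*, Invent. Math. 61 (1980).
- **[L]** F. Ledrappier, *Propriétés ergodiques des mesures de Sinaï*, Publ. Math. IHÉS 59 (1984).
- **[LZ]** M. Leguil, Z. Zhang, *$C^r$-prevalence of stable ergodicity for a class of partially hyperbolic systems*, arXiv:1507.03556.
- **[M]** K. Marton, *A simple proof of the blowing-up lemma*, IEEE Trans. Inform. Theory 32 (1986).
- **[O]** D. Ornstein, *Ergodic Theory, Randomness, and Dynamical Systems*, Yale University Press, 1974.
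- **[PS]** Ya. Pesin, Ya. Sinai, *Gibbs measures for partially hyperbolic attractors*, Ergodic Theory Dynam. Systems 2 (1982).
- **[S]** P. Shields, *Almost block independence*, Z. Wahrsch. Verw. Gebiete 49 (1979).
- **[T]** M. Tsujii, *Physical measures for partially hyperbolic surface endomorphisms*, Acta Math. 194 (2005).
- **[Z]** E. Zehnder, *Note on smoothing symplectic and volume-preserving diffeomorphisms*, in Lecture Notes in Math. 597, Springer, 1977.
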